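\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\KN}{\mathbin{\bigcirc\mspace{-15mu}\wedge\mspace{3mu}}}
\newcommand{\II}{\,\mathrm{id}\KN\mathrm{id}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\pf}{\noindent{\bf Proof}.\ \ }
\newcommand{\eop}{\hfill$\Box$\par\vspace*{0.2cm}}
\newcommand{\hd}[1]{\par\vspace*{0.2cm}\noindent{\bf #1}.\ \ }

\begin{document}

\title{Complete orbifolds of dimension $n\geq 4$ with uniformly positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a connected orbifold of dimension $n\geq4$, with arbitrary singularities, carries a complete metric of bounded curvature and uniformly positive isotropic curvature if and only if it is a connected sum of spherical orbifolds with bounded valence. No lower bound on volume or injectivity radius is assumed, and neither curvature hypothesis can be dropped. This extends work of Brendle, Huang and Brendle-Tsiamis. The main step is an injectivity radius estimate for the universal cover, which we obtain from a Liouville theorem for stable minimal planes. It is combined with an equivariant Ricci flow with surgery.
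\end{abstract}

\section{Introduction}

The isotropic curvatures of a Riemannian manifold or orbifold of dimension $n\geq4$ are the numbers
\begin{equation*}
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234},
\end{equation*}
computed in orthonormal 4-frames. Following Micallef and Moore \cite{MM}, the metric has positive isotropic curvature (PIC) if they are all positive. In this paper, uniformly PIC means that they are bounded below by a positive constant.

Compact PIC 4-manifolds were classified by Hamilton \cite{H97}, Chen-Zhu \cite{CZ} and Chen-Tang-Zhu \cite{CTZ}. For $n\geq12$, Brendle \cite{B19} classified those without nontrivial incompressible $(n-1)$-dimensional space forms. Huang \cite{Hu19} removed this restriction by working with orbifolds with isolated singularities, and sharpened the conclusion in \cite{Hu23}. Brendle's pinching estimate, the only step that needs $n\geq12$, was extended to $n\geq9$ by Chen \cite{Ch}, to $n=8$ by Cho \cite{Cho}, and to all $n\geq5$ by Brendle-Tsiamis \cite{BT}; see \cite{CW1} for another approach when $n=5,6$. Huang has also treated noncompact spaces of bounded geometry \cite{Hu13}, \cite{Hu23b}, and 4-orbifolds of bounded geometry with general singularities \cite{Hu15}.

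These results assume a lower bound for the volume of unit balls and, for $n\geq5$, that the singularities are isolated. We remove both assumptions and obtain the following characterization.

\begin{thm}\label{main}
Let $\OO$ be a connected orbifold of dimension $n\geq4$. The following are equivalent.

(a) $\OO$ admits a complete uniformly PIC metric of bounded curvature.

(b) $\OO$ is diffeomorphic to a connected sum of spherical orbifolds with bounded valence.

\noindent In particular, a compact connected orbifold admits a PIC metric if and only if it is a finite connected sum of spherical orbifolds.
\end{thm}

\noindent(For $n\geq5$, the curvature conditions in (a) just say that the isotropic curvatures lie between two positive constants.) Compare Theorems 1.1 and 1.3 in \cite{Hu19}, Theorem 1.7 in \cite{Hu23} and Theorem 1.2 in \cite{Hu23b}.

All our orbifolds are smooth and effective. The connected sums in (b) are defined as follows. Take countably many finite groups $\Gamma_v\subset O(n+1)$, and for each $v$ a finite $\Gamma_v$-invariant set $P_v\subset\Sp^n$. Divide the disjoint union of the sets $P_v/\Gamma_v$ into pairs. For each pair, represented by $p$ and $p'$, take a linear isomorphism $T_p\Sp^n\to T_{p'}\Sp^n$ which conjugates the stabilizer of $p$ onto that of $p'$. Now delete from the orbifolds $\Sp^n//\Gamma_v$ small balls around these points, and identify the boundaries by the induced maps. Self-connected sums are allowed. The sum has bounded valence if $\sup_v|P_v|<\infty$. This does not bound the orders of the groups $\Gamma_v$.

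The next statement extends the conjectures of Gromov and Schoen (Corollary 1.2 in \cite{Hu19}) to orbifolds.

\begin{cor}\label{cover}
A compact connected PIC orbifold of dimension $n\geq4$ is finitely covered by $\Sp^n$ or by a connected sum of copies of $\Sp^{n-1}\times\Sp^1$. Its orbifold fundamental group is virtually free.
\end{cor}

Neither curvature hypothesis in (a) can be dropped, even for simply connected manifolds. The examples below are warped products over a surface, of the kind used by Chow and Wang \cite{CW2} to disprove Gromov's width conjecture.

\begin{prop}\label{sharp}
For $n\geq4$ the manifold $\mathbb{R}^2\times\Sp^{n-2}$ is not a connected sum of spherical orbifolds. It admits a complete uniformly PIC metric. It also admits a complete PIC metric with bounded curvature and positive injectivity radius.
\end{prop}

Theorem \ref{main} rests on two results. The first says that singularities and collapsing both disappear on the universal cover. It may be compared with Klingenberg's estimate for quarter-pinched manifolds and with the estimates of \cite{FR}, \cite{PT} under positive pinching; here there is no diameter bound.

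\begin{thm}\label{inj}
For $n\geq4$ and $\sigma>0$ there is $\iota=\iota(n,\sigma)>0$ with the following property. Let $\OO$ be a complete connected Riemannian $n$-orbifold with $|\sec|\leq1$ and isotropic curvature at least $\sigma$. Then the universal cover of $\OO$ is a manifold, and its injectivity radius is at least $\iota$.
\end{thm}

\begin{thm}\label{equiv}
Let $M$ be a complete, simply connected, uniformly PIC manifold of dimension $n\geq4$ with bounded curvature. Let $G$ be a closed group of isometries of $M$ whose identity component is compact. Then $M$ is $G$-equivariantly diffeomorphic to a connected sum, along a tree of bounded valence, of unit spheres which $G$ permutes isometrically. If $M$ is compact, it is equivariantly diffeomorphic to $\Sp^n$ with an orthogonal action of $G$.
\end{thm}

To prove Theorem \ref{inj} we span a short loop, or a loop which only sees a local group, by a stable harmonic disk, using the method of Sacks-Uhlenbeck \cite{SU}. Rescaling as in Brody's lemma gives a stable conformal harmonic plane with bounded derivative. Its area may be infinite, so the splitting theorem used in \cite{MM} is not available. We construct isotropic holomorphic sections instead by a loop group factorization, on domains selected by a length-area argument in the manner of Ahlfors. Related instability results are due to Fraser \cite{F} for tori, to M. Li \cite{Li} for planes uniformly conformal to $\mathbb{C}$ in 4-manifolds, and to C. Li and Wang \cite{LW} for finite covers of closed surfaces.

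Theorem \ref{inj} does not use the Ricci flow. Theorem \ref{equiv} uses the flow with surgery of \cite{B19}, \cite{Hu13}, \cite{Hu19}, \cite{Hu23b} and, for $5\leq n\leq11$, the pinching estimate of \cite{BT}. Several of these are preprints, and what we take from them is stated in Theorem \ref{flow}. Equivariant surgery follows ideas of Dinkelbach-Leeb \cite{DL} and Bessi\`eres-Besson-Maillot \cite{BBM} in dimension three. The action on a cap is identified by closing the cap off and running the flow, as in Proposition 6.17 of \cite{B19} and Proposition 2.5 of \cite{Hu19}.

Section 2 contains the Liouville theorem and Section 3 the proof of Theorem \ref{inj}. In Section 4 we make the surgery equivariant. The remaining results are proved in Section 5. The appendix collects the facts about necks that we need.

\section{A Liouville theorem for stable planes}

Let $(\cdot,\cdot)$ be the standard bilinear form on $\mathbb{C}^n$, and $|\cdot|$ the Hermitian norm. We consider connections $\nabla=d+A$ on $\mathbb{C}\times\mathbb{C}^n$, where $A\in W^{1,4}_{loc}$ takes values in the real Lie algebra $\mathfrak{so}(n)$. A section $s$ is holomorphic if $\nabla_{\bar z}s=0$. Such sections lie in $W^{2,4}_{loc}\subset C^1$, local holomorphic frames exist, and $(\cdot,\cdot)$ is holomorphic. If $S$ is a nowhere vanishing holomorphic section of a Hermitian bundle with curvature $F=F(\partial_x,\partial_y)$, the Bochner formula gives
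\begin{equation}\label{boch}
\Delta\log|S|^2\geq-2|F|.
\end{equation}
Integrals in this section are taken with respect to Lebesgue measure.

\begin{prop}\label{liou}
Let $n\geq4$ and $\sigma,K>0$. Let $\nabla$ be as above, and let $\xi$ be a bounded holomorphic section with $(\xi,\xi)=0$ and $|F|\leq K|\xi|^2$. Suppose that
\begin{equation}\label{stab}
\sigma\int|s\wedge\xi|^2\leq\int|\nabla_{\bar z}s|^2
\end{equation}
for all compactly supported sections $s\in C^0\cap W^{1,2}$ with $(s,s)=(s,\xi)=0$. Then $\xi\equiv0$.
\end{prop}

\pf Suppose not, and put $\rho=|\xi|^2$. By the Weierstrass theorem, $\xi=\varphi\xi_0$ with $\varphi$ entire and $\xi_0$ holomorphic and nowhere zero. Let $L$ be the line bundle spanned by $\xi_0$, let $L^\perp$ be its annihilator for $(\cdot,\cdot)$, and let $N=L^\perp/L$. This is a holomorphic bundle of rank $k=n-2\geq2$, on which $(\cdot,\cdot)$ is nondegenerate.

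Each $s\in L^\perp$ can be written as $s^\perp+b\xi_0$, where $s^\perp$ lies in the complexification of the real bundle $\nu$ orthogonal to $\mathrm{Re}\,\xi_0$ and $\mathrm{Im}\,\xi_0$. We have $(s,s')=(s^\perp,s'^\perp)$ and $|s^\perp|=|s\wedge\xi_0|/|\xi_0|$. By (\ref{boch}),
\begin{equation*}
\mu:=\Delta\log|\xi_0|^2+4K\rho\geq0.
\end{equation*}

\hd{Step 1} Let $s$ be a holomorphic section of $L^\perp$ over an open set, with $(s,s)=0$. Let $\psi$ be a real Lipschitz function with compact support in that set. We claim that
\begin{equation}\label{weight}
4\sigma\int\psi^2|s^\perp|^2\rho\leq\int|\nabla\psi|^2|s^\perp|^2.
\end{equation}
Since points have zero capacity, we may assume that $\psi$ vanishes near the zeros of $\varphi$. The Cauchy transform then gives $\alpha\in C^0\cap W^{1,2}_{loc}$ with $\alpha_{\bar z}=\psi_{\bar z}b/\varphi$ and $\alpha=O(1/|z|)$. Let $\chi_R$ be a cutoff function which is $1$ for $|z|\leq R$ and $0$ for $|z|\geq2R$, with $|\nabla\chi_R|\leq2/R$. The section $\tilde s=\psi s-\chi_R\alpha\xi$ is admissible in (\ref{stab}). For large $R$,
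\begin{equation*}
\tilde s\wedge\xi=\psi\,s\wedge\xi,\qquad\nabla_{\bar z}\tilde s=\psi_{\bar z}s^\perp-(\chi_R)_{\bar z}\alpha\xi.
\end{equation*}
The last term tends to $0$ in $L^2$ as $R\to\infty$, because $\xi$ is bounded. This proves (\ref{weight}).

\hd{Step 2} Fix $0<\varepsilon<1/4$ and put $K'=4K+4$. We find a disk $D$ centered at $0$ such that, with $a=\int_D\rho>0$,
\begin{equation}\label{disk}
\int_D\mu\leq K'a,\qquad\inf_{\chi|_{\partial D}=1}\int_D(|\nabla\chi|^2+\rho\chi^2)\leq\varepsilon^2a.
\end{equation}
Let $a(t)$ and $m(t)$ be the integrals of $\rho$ and $\mu$ over $\{|z|<e^t\}$, and let $I(T)=\int_0^Ta(t)\,dt$. The function $\log\rho$ is bounded above and satisfies $\Delta\log\rho\geq\mu-4K\rho$ as a distribution. So Jensen's formula gives a constant $C_0$ with
\begin{equation}\label{jensen}
\int_0^Tm(t)\,dt\leq4K\,I(T)+C_0\qquad\text{for all }T>0.
\end{equation}
For $\eta>0$, consider the function which is $0$ for $\log|z|\leq t-\eta$ and rises linearly in $\log|z|$ to the value $1$ at $\log|z|=t$. It shows that the infimum in (\ref{disk}) for $D=\{|z|<e^t\}$ is at most $2\pi/\eta+a(t)-a(t-\eta)$.

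If $a(t)$ is bounded, then $m(\infty)\leq4Ka(\infty)$ by (\ref{jensen}). It suffices to take $t$ large and $\eta=t/2$.

If $a(t)$ is unbounded, take $\eta=\varepsilon^2/(2\pi K')$. We have $I(T)/T\to\infty$. Also $I(T)=O(e^{2T})$, so there are arbitrarily large $T$ with $a(T)=I'(T)\leq3I(T)$. For such $T$,
\begin{equation*}
\int_0^T\Big(m(t)+\frac{a(t)-a(t-\eta)}{\eta}+\frac1{\eta^2}\Big)dt\leq4KI(T)+C_0+a(T)+\frac{T}{\eta^2}\leq K'I(T).
\end{equation*}
Hence the integrand is at most $K'a(t)$ for some $t$. This $t$ gives (\ref{disk}).

\hd{Step 3} Let $\chi$ attain the infimum in (\ref{disk}). Then $\chi\in C^2(\bar D)$, $\Delta\chi=\rho\chi$ and $0<\chi\leq1$. Integration by parts shows that the infimum equals $\int_D\rho\chi$. By Fubini's theorem,
\begin{equation*}
\int_\varepsilon^1\Big(\int_{\{\chi<\tau\}}\frac{\chi}{\tau}\,\mu\Big)\frac{d\tau}{\tau}\leq\int_D\mu.
\end{equation*}
So we can choose a regular value $\tau\in(\varepsilon,1)$ such that $\Omega=\{\chi<\tau\}$ and $\zeta=\chi/\tau$ satisfy
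\begin{equation}\label{zeta}
\int_\Omega\zeta\mu\leq\frac{2K'a}{\log(1/\varepsilon)},\qquad\int_D\rho\zeta\leq\varepsilon a,\qquad\int_\Omega|\nabla\zeta|^2\leq\varepsilon a.
\end{equation}
For the last inequality we used $\int_\Omega|\nabla\zeta|^2=\int_\Omega(1-\zeta)\rho\zeta$. The second inequality implies $\int_{\{\zeta<1/2\}}\rho\geq a/2$. By the maximum principle, $\Omega$ is a finite union of Jordan domains with disjoint closures.

\hd{Step 4} We construct holomorphic sections $s_\pm$ of $L^\perp$ over $\Omega$, continuous on $\bar\Omega$, with
\begin{equation}\label{pair}
(s_\pm,s_\pm)=0,\qquad(s_+,s_-)=1,\qquad|s_\pm^\perp|\leq3/2\ \text{ on }\partial\Omega.
\end{equation}
Over $\mathbb{C}$ the map $L^\perp\to N$ splits holomorphically, so it is enough to find sections of $N$.

The bundle $N$ has a global holomorphic frame, say with Gram matrix $H(z)$. Changing the frame by a solution of $P'=-\frac12H^{-1}H'P$, we can make the Gram matrix the identity. Comparing this frame with a continuous orthonormal frame of $\nu$, we get a continuous map $\Phi:\mathbb{C}\to SO(k,\mathbb{C})$ such that a vector with coordinates $v$ has $|s^\perp|=|\Phi v|$.

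Identify the closure of a component of $\Omega$ with the closed unit disk by a Riemann map. Choose a smooth loop $\Phi_1$ in $SO(k,\mathbb{C})$ with $|\Phi\Phi_1^{-1}|\leq3/2$ on the circle. By Theorem 8.1.1 in \cite{PS}, there is a unique factorization $\Phi_1=UB$ in which $U$ is a based unitary loop and $B$ extends holomorphically to the disk with values in $GL(k,\mathbb{C})$. Taking inverse transposes and using uniqueness, we get $B^TB=I$. The sections with coordinates $B^{-1}(e_1\pm ie_2)/\sqrt2$ satisfy (\ref{pair}), because $\Phi B^{-1}=\Phi\Phi_1^{-1}U$ on the circle.

Put $w=\frac12(|s_+^\perp|^2+|s_-^\perp|^2)$ and $h=\log w$. By (\ref{pair}), $h\geq0$ on $\Omega$ and $h<1$ near $\partial\Omega$. Apply (\ref{boch}) to the section $(s_+\wedge\xi_0,s_-\wedge\xi_0)$ of two copies of $\Lambda^2\mathbb{C}^n$, whose curvature is at most $2K\rho$. This gives
\begin{equation*}
\Delta h\geq-4K\rho-\Delta\log|\xi_0|^2=-\mu.
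\end{equation*}

\hd{Step 5} Let $f$ be the convex function with $f(0)=0$ and $f'(t)=\min\{1,(t-1)_+\}$. Then $f(h)$ has compact support in $\Omega$, and $\Delta f(h)\geq1_{\{1<h<2\}}|\nabla h|^2-\mu$. Multiplying by $\zeta$ and integrating, we obtain
\begin{equation}\label{cacc}
\int_{\{1<h<2\}}\zeta|\nabla h|^2\leq\int_\Omega\zeta\mu+\int_\Omega f(h)\rho\zeta.
\end{equation}
Define
\begin{equation*}
\psi=\min\{1,\ (h-1)_++2(1-\zeta)\},\qquad W=\int_\Omega\psi^2w\rho.
\end{equation*}
The function $\psi$ is Lipschitz, vanishes on $\partial\Omega$, and equals $1$ where $\zeta<1/2$. So $W\geq a/2$. Moreover $f(h)\leq hf'(h)\leq w^{1/2}\psi$. By the Cauchy-Schwarz inequality, the last term in (\ref{cacc}) is at most $(\varepsilon aW)^{1/2}$.

Where $\psi<1$ we have $w<e^2$ and $\zeta>1/2$. Thus
\begin{equation*}
w|\nabla\psi|^2\leq e^2\big(4\zeta1_{\{1<h<2\}}|\nabla h|^2+8|\nabla\zeta|^2\big).
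\end{equation*}
Apply (\ref{weight}) to $s_\pm$ and $(\psi-\eta)_+$, add, and let $\eta\to0$. With (\ref{zeta}) and (\ref{cacc}) this gives
\begin{equation*}
4\sigma W\leq e^2\Big(\frac{8K'a}{\log(1/\varepsilon)}+4(\varepsilon aW)^{1/2}+8\varepsilon a\Big).
\end{equation*}
Since $a\leq2W$, this is impossible when $\varepsilon$ is small. \eop

\section{The injectivity radius of the universal cover}

In this section $D$ is the closed unit disk. A map to an orbifold is given by local lifts to charts together with a cocycle of changes of charts, as in Chapter III.$\mathcal{G}$ of \cite{BH}. These are the loops and homotopies which define the orbifold fundamental group. For such a map $u$, the pullback $u^*T\OO$ is an ordinary Euclidean vector bundle with a connection. For $\alpha\geq1$ let
\begin{equation*}
E_\alpha(u)=\int_D(1+|du|^2)^\alpha.
\end{equation*}
Stability will refer to variations supported in the interior of $D$.

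\begin{lem}\label{blow}
Let $\OO_j$ be $n$-orbifolds with $|\sec|\leq1$ and isotropic curvature at least $\sigma>0$. Let $u_j:D\to\OO_j$ be smooth stable critical points of $E_{\alpha_j}$, where $\alpha_j\to1$. Suppose that the boundary loops satisfy $|c_j'|+|\nabla c_j'|\leq\ell_j$, and put $m_j=\max|du_j|$. Then neither of the following can occur:

(a) $\ell_j$ and $\int|du_j|^2$ are bounded, and $m_j\to\infty$;

(b) $\alpha_j=1$, $\ell_j\to0$ and $m_j\geq1/2$.
\end{lem}

\pf Suppose that (a) or (b) holds. Choose $z_j$ with $|du_j|(z_j)=m_j$, and put $v_j(z)=u_j(z_j+z/m_j)$ and $\xi_j=\partial_zv_j$. After passing to a subsequence, the domains $D_j$ of the $v_j$ converge to a closed disk, a closed half-plane or the plane. Call the limit $D_\infty$. On compact sets we identify $D_j$ with $D_\infty$ by diffeomorphisms which converge smoothly to the identity.

The curvature of $v_j^*T\OO_j$ is at most $C|dv_j|^2\leq C$. By Uhlenbeck's compactness theorem \cite{U}, \cite{We}, we can choose orthonormal frames so that, along a subsequence, the connection forms converge on compact sets, weakly in $W^{1,4}$ and uniformly. The Euler-Lagrange equation gives
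\begin{equation}\label{EL}
|\nabla_{\bar z}\xi_j|\leq C(\alpha_j-1)|\nabla\xi_j|.
\end{equation}
Let $T$ be the unit tangent of the boundary, viewed as a complex number. The tangential derivative of $v_j$ is $2\,\mathrm{Re}(T\xi_j)$, and it tends to $0$ in $C^1$.

We use the $L^4$ estimate for $\bar\partial$, in the interior and at the boundary with $\mathrm{Re}(T\xi_j)$ prescribed. For large $j$ the right side of (\ref{EL}) can be absorbed, so $\xi_j$ is bounded in $W^{1,4}$ on compact sets. A subsequence converges locally uniformly on $D_\infty$ to a holomorphic section $\xi$. It satisfies $|\xi|\leq|\xi(0)|=1/2$, $|F|\leq K(n)|\xi|^2$, and $\mathrm{Re}(T\xi)=0$ on $\partial D_\infty$.

\hd{Claim} The holomorphic function $q=(\xi,\xi)$ vanishes.

\hd{Proof of Claim} In case (a), $q$ is integrable and $D_\infty$ is the plane or a half-plane. In the latter case $T^2q$ is real on the boundary, and we extend $q$ by reflection. An integrable entire function is zero.

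In case (b), $q_j=(\partial_zu_j,\partial_zu_j)$ is holomorphic on $D$. On $\partial D$,
\begin{equation*}
4\,\mathrm{Re}(z^2q_j)=|\partial_ru_j|^2-|\partial_\theta u_j|^2\geq-\ell_j^2.
\end{equation*}
So $\ell_j^2+4z^2q_j$ has nonnegative real part, and its Taylor coefficients are bounded by $2\ell_j^2$. Hence $|q_j|\leq\ell_j^2/(1-|z|)$. After rescaling,
\begin{equation*}
|(\xi_j,\xi_j)|\leq\frac{\ell_j^2}{m_j\,\mathrm{dist}(\cdot,\partial D_j)}\to0
\end{equation*}
in the interior of $D_\infty$. \eop

On $\partial D_\infty$ the vector $T\xi$ is purely imaginary and isotropic, hence zero. If the boundary were nonempty, the components of $\xi$ in a local holomorphic frame would vanish on a boundary arc, and so $\xi\equiv0$. Therefore $D_\infty=\mathbb{C}$.

It remains to verify (\ref{stab}). The second variation of $E_{\alpha_j}$ shows that, for real sections $s$ with compact support,
\begin{equation*}
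\int(m_j^{-2}+|dv_j|^2)^{\alpha_j-1}\Big((2\alpha_j-1)|\nabla s|^2-\sum_iR(s,\partial_iv_j,s,\partial_iv_j)\Big)\geq0.
\end{equation*}
The weight is bounded, and it tends to $1$ away from the isolated zeros of $\xi$. So the index form $I_j$ of the ordinary energy satisfies $\liminf I_j(s,\bar s)\geq0$ for each fixed, compactly supported complex section $s\in C^0\cap W^{1,2}$. Integration by parts and the Bianchi identity give the formula of \cite{MM},
\begin{equation*}
I_j(s,\bar s)=4\int\big(|\nabla_{\bar z}s|^2-R(s,\xi_j,\bar s,\bar\xi_j)\big).
\end{equation*}
If $(s,s)=(s,\xi)=0$, then $R(s,\xi_j,\bar s,\bar\xi_j)\geq\frac\sigma4|s\wedge\xi|^2-o(1)$ uniformly, since the curvature tensors are bounded. Thus (\ref{stab}) holds with $\sigma/4$ in place of $\sigma$. This contradicts Proposition \ref{liou}. \eop

\noindent{\bf Proof of Theorem \ref{inj}}.\ \ We may assume that $\OO$ is simply connected as an orbifold. We consider two kinds of loops $c:\partial D\to\OO$.

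(1) If $p$ is a singular point and $\gamma\neq1$ lies in its local group, $c$ is the constant path at $p$ closed up by $\gamma$. We put $\ell=0$.

(2) If $\OO$ is a manifold with a geodesic loop at $p$ of length $0<\ell<1$, $c$ is this loop, reparametrized by a fixed function which is stationary near the base point.

In both cases $c$ is smooth, $|c'|+|\nabla c'|\leq C\ell$, and $c$ extends to $D$.

Every $C^1$ extension $u$ has $\max|du|\geq1/2$. To see this, give the ball $B$ of radius $\pi$ in the uniformized tangent space at $p$ the metric pulled back by $\exp_p$. Paths from $p$ of length less than $\pi$ lift to $B$. If $\max|du|<1/2$, we can lift $u$ along the chords from the base point, so $c$ lifts to a closed loop in $B$. In case (2) this is absurd, as the lift is a radial segment. In case (1) the lift is constant, so $c^*T\OO$ has trivial holonomy. But this holonomy is $\gamma$.

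For $\alpha>1$, minimize $E_\alpha$ among the $W^{1,2\alpha}$ extensions of $c$. The underlying maps of a minimizing sequence are uniformly H\"older continuous, and stay in a compact subset of $|\OO|$. After passing to a subsequence, $D$ has a fixed finite cover by small convex sets, on each of which all the maps lift to a fixed chart. There are only finitely many possibilities for the cocycles and for the lifts of $c$, so we may assume that these are fixed too. Weak lower semicontinuity now gives a minimizer $u_\alpha$.

Regularity is a local question. For $\alpha$ close to $1$, $u_\alpha$ is smooth by Proposition 2.3 in \cite{SU}. The proof there, by difference quotients and linear $L^p$ theory, applies up to the boundary for smooth Dirichlet data.

The energies of the $u_\alpha$ are bounded as $\alpha\to1$. By Lemma \ref{blow}(a), so is $\max|du_\alpha|$. The estimate following (\ref{EL}) then bounds $u_\alpha$ in $W^{2,4}$ in charts. Thus a subsequence converges in $C^1$ to a harmonic extension $u$ of $c$. It is smooth and stable, and $\max|du|\geq1/2$.

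In case (1), the constant sequence $u_j=u$ contradicts Lemma \ref{blow}(b). So $\OO$ is a manifold. By Lemma \ref{blow}(b) again, the lengths of geodesic loops have a lower bound $\ell_0(n,\sigma)>0$. Since $\sec\leq1$, the injectivity radius is at least $\min\{\pi,\ell_0/2\}$. \eop

\section{Equivariant surgical solutions}

We write $R$ for the scalar curvature, and $C_{\mathrm{PIC}}$, $C_{\mathrm{PIC2}}$ for the cones of curvature tensors with nonnegative isotropic curvature and nonnegative complex sectional curvature. Necks, caps, the set $\NN$, its leaves and its metric $\hat g$ are defined in the appendix.

A canonical neighborhood of a point $x$ is an open set $U$ with $x\in U\subset B(x,CR(x)^{-1/2})$ and $C^{-1}R(x)<R<CR(x)$ on $U$, which is an $\varepsilon$-neck centered at $x$, an $\varepsilon$-cap centered at $x$, or a compact component with strictly PIC2. We use the Ricci flow with surgery in the following form.

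\begin{thm}[\cite{B19}, \cite{BT}, \cite{Hu13}, \cite{Hu19}, \cite{Hu23b}]\label{flow}
Let $(M,g_0)$ be a complete, simply connected, uniformly PIC manifold of dimension $n\geq4$, with bounded curvature and positive injectivity radius. There are $\theta>0$, an increasing function $f$ with $f(s)/s\to0$ as $s\to\infty$, and, for each small $\varepsilon>0$, a constant $C$ with the following property. One can choose $r$, $\delta$ and $\delta'\leq\delta$, in this order and each as small as desired, and then $h<\delta'r$ and an arbitrarily large $D$, so that the procedure below can be carried out. Put
\begin{equation*}
M_{lo}=\{R\leq2r^{-2}\},\qquad M_{hi}=\{R\geq Dh^{-2}\}.
\end{equation*}
Run the Ricci flow until $\sup R=2Dh^{-2}$. Take any family of disjoint strong $\delta$-necks, centered at points with $R=h^{-2}$, which separates $M_{lo}$ from $M_{hi}$. Do Hamilton's surgery on these necks, discard the components on which $R\geq r^{-2}$ everywhere, and start again. Moreover:

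(i) At all times, and also on the discarded components, the curvature is bounded, $R\geq\inf R_{g_0}$, and
\begin{equation*}
\Rm-\theta R\II\in C_{\mathrm{PIC}},\qquad\Rm+f(R)\II\in C_{\mathrm{PIC2}}.
\end{equation*}

(ii) Every point with $R\geq r^{-2}$ has a canonical neighborhood, both before and directly after a surgery.

(iii) Suppose that a curve joins $M_{lo}$ to $M_{hi}$, and that each of its points with $2Cr^{-2}\leq R\leq C^{-1}Dh^{-2}$ is the center of an $\varepsilon$-neck. Then each of its points with $R=h^{-2}$ is the center of a strong $\delta'$-neck.

(iv) After finitely many surgery times nothing is left.
\end{thm}

\noindent{\bf Remark}. For $n\geq12$ this is Propositions 3.4, 3.5, 3.9 and Theorem 3.10 of \cite{Hu19}, in the version for complete manifolds given in Section 3 of \cite{Hu23b}. Our $(\varepsilon,C)$ is $(4\varepsilon,4C)$ there. The dimension enters only through the pinching sets of Theorem 1.2 in \cite{B19}, which \cite{BT} provides for all $n\geq5$. For $n=4$ the flow is constructed in \cite{Hu13}, and (i) follows from Hamilton's pinching estimates \cite{H97}. By Lemma \ref{noquot} and van Kampen's theorem, all components remain simply connected manifolds.

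Our formulation records three freedoms in those constructions.

First, the a priori estimates are proved for arbitrary choices of surgery necks. The particular family in the proof of Proposition 3.5 of \cite{Hu19} is used only through the separation property, which is the Claim there.

Second, the canonical neighborhood property is proved by contradiction along sequences $r_j,\delta_j\to0$, so these parameters may be taken small. We take $h$ and $D$ from Proposition 3.4 of \cite{Hu19} applied to $\delta'$; they then serve for $\delta$ too, and $D$ may be increased.

Third, we keep all components containing a point with $R<r^{-2}$, even if they are covered by necks and caps. The estimates use only that the other components are discarded, and that $R\leq Dh^{-2}$ on those which are kept.

\vspace*{0.2cm}
Now let $G$ be as in Theorem \ref{equiv}. By uniqueness \cite{CZ06}, a proper isometric action of $G$ remains isometric under the smooth flow. The next lemma carries it through the surgeries.

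\begin{lem}\label{necks}
Suppose that $\delta'\ll\delta\ll\varepsilon$ and $D\geq8C$, and that the solution is $G$-invariant up to a surgery time. Then the necks in Theorem \ref{flow} can be chosen so that $G$ permutes them and acts in their parametrizations by elements of $O(n)$.
\end{lem}

\pf For a leaf $\Sigma$ let $\hat R(\Sigma)=\max_\Sigma R$. Call a compact union of leaves $T\cong\Sp^{n-1}\times[s,s']$ a transition tube if $\hat R=h^{-2}/4$ at one end, $\hat R=4h^{-2}$ at the other, and $\hat R$ lies strictly between these values inside. The interior of $T$ is a component of $\{h^{-2}/4<\hat R<4h^{-2}\}\subset\NN$. So distinct transition tubes have disjoint interiors. The stabilizer of $T$ cannot exchange its ends and preserves $\hat g$. Hence it preserves each leaf of $T$.

Call $T$ good if it contains a center $y$ of a strong $\delta'$-neck with $R(y)=h^{-2}$. Choose one tube in each $G$-orbit of good tubes, and one such $y$ in it. The canonically parametrized $\delta$-neck centered at $y$ is strong. It lies in the interior of $T$, because $h^2R$ is close to $1$ on it. The $G$-translates of these necks form a disjoint family with the required symmetry.

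We check the separation property. Let $x\in M_{lo}$ and $z\in M_{hi}$ lie in the same component, and join them by a minimizing geodesic $\gamma$. If $y\in\gamma$ has $2Cr^{-2}\leq R(y)\leq C^{-1}Dh^{-2}$, its canonical neighborhood contains neither $x$ nor $z$. So it is not a compact component. It is not a cap either, since a minimizing geodesic cannot enter the core of a cap and leave again through its neck. Thus it is a neck, and Theorem \ref{flow}(iii) applies to $\gamma$.

Take a subsegment of $\gamma$ on which $R$ goes from $h^{-2}/8$ to $8h^{-2}$ and stays between these values. It lies in $\NN$, and it runs through a transition tube $T$ from one end to the other. So it contains a point of $T$ with $R=h^{-2}$, and $T$ is good.

Therefore $\gamma$ runs through one of our necks. Being minimizing, it does not return to the central leaf after leaving the neck. That leaf separates the component, which is simply connected. Hence it separates $x$ from $z$. \eop

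To identify the action on the discarded components we use the following consequence of the differentiable sphere theorem.

\begin{lem}\label{round}
Given $n\geq4$ and $C'$, there is $\eta>0$ with the following property. Let $(Y,g)$ be a compact simply connected $n$-manifold with diameter at most $C'$, $|\Rm|\leq C'$, isotropic curvature at least $1/C'$, and $\Rm+\eta\II\in C_{\mathrm{PIC2}}$. Then $Y$ has a round metric which is invariant under all isometries of $g$.
\end{lem}

\pf Suppose that $(Y_j,g_j)$ are counterexamples with $\eta_j\to0$. By Theorem \ref{inj}, their injectivity radii are bounded below. The Ricci flows $g_j(t)$ exist on a common interval $[0,T]$ with uniformly bounded curvature.

Both cones are preserved by Hamilton's ODE \cite{BS}, whose right side is Lipschitz on bounded sets. So the maximum principle gives a constant $\Lambda$ such that $\Rm+e^{\Lambda t}\eta_j\II\in C_{\mathrm{PIC2}}$ and the isotropic curvature is at least $e^{-\Lambda t}/C'$. A subsequence converges, for $t\in(0,T]$, to a flow on a compact simply connected manifold $Y$ which is PIC and weakly PIC2.

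By \cite{MM}, $Y$ is a homotopy sphere. By Berger's theorem, its holonomy group is therefore $SO(n)$. Recall that weakly PIC2 means
\begin{equation*}
R_{1313}+\lambda^2R_{1414}+\mu^2R_{2323}+\lambda^2\mu^2R_{2424}-2\lambda\mu R_{1234}\geq0\quad\text{for }\lambda,\mu\in[-1,1].
\end{equation*}
For fixed $\lambda,\mu$, the set of frames giving equality at time $T/2$ is invariant under parallel transport, by Proposition 9 in \cite{BS08}. If it were nonempty, averaging over $SO(n)$ would give $R=0$.

So the limit is strictly PIC2 at time $T/2$, and so is $g_j(T/2)$ for large $j$. By \cite{BS}, the normalized flow of $g_j$ converges to a round metric. This metric is invariant under the isometries of $g_j$, a contradiction. \eop

We now make equivariant connected sums precise. Let $G$ act properly on a manifold $X$, not necessarily connected. A gluing datum consists of a closed discrete invariant set $P\subset X$, an equivariant free involution $p\mapsto p'$ of $P$, and an equivariant family of linear isomorphisms $a_p:T_pX\to T_{p'}X$ with $a_{p'}=a_p^{-1}$. Replace each $p\in P$ by the sphere of rays in $T_pX$, and identify these spheres in pairs by the $a_p$. We get a $G$-manifold $X^\sharp$.

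By the uniqueness of equivariant collars \cite{B72}, $X^\sharp$ is well defined up to equivariant diffeomorphism. An equivariant diffeomorphism of $X$ carries gluing data to gluing data and preserves the result. The images in $X^\sharp$ of the blown-up components of $X$ are called pieces.

Call a Riemannian $G$-manifold standard if it is equivariantly diffeomorphic to some $X^\sharp$, where $X$ is a disjoint union of unit spheres permuted isometrically by $G$, the number of gluing points on a sphere is bounded, and the pieces have bounded diameter.

A gluing sphere in $X^\sharp$ can be replaced by two nearby parallel copies, which bound a new piece with two gluing points. In this way we can make the gluing spheres avoid a given closed discrete invariant set. We can also arrange that no element of $G$ exchanges $p$ and $p'$.

\begin{prop}\label{discard}
If $r$ is small enough in terms of $n,\theta,f,\varepsilon$ and $C$, then the union of the components discarded at a $G$-invariant surgery is standard.
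\end{prop}

\pf It suffices to treat one component $W$ in each orbit, under the action of its stabilizer $G_W$, with bounds independent of $W$. Every point of $W$ has a canonical neighborhood, of diameter at most $2Cr$. Below, a cap means a canonical neighborhood of cap type.

Rescale a canonical neighborhood of $x$ by $R(x)$. By Theorem \ref{flow}(i), its curvature is bounded above and its isotropic curvature is bounded below by positive constants depending only on $n,\theta,C$. It also satisfies $\Rm+\eta\II\in C_{\mathrm{PIC2}}$ with $\eta=f(CR(x))/R(x)$. This number is uniformly small when $r$ is small.

If $W$ is itself a canonical neighborhood, or is the union of two caps, then Lemma \ref{round} shows that it is equivariantly a round sphere. Assume now that neither holds.

Let $\mathcal{D}$ be the family of compact domains which are bounded by one leaf and contained in a cap. A point of $W\setminus\NN$ is the center of a cap, so it lies in the interior of a member of $\mathcal{D}$. Leaves are separating, and any two are equal or disjoint. Hence two members of $\mathcal{D}$ are disjoint, are nested, or cover $W$, and the last case has been excluded. Comparing volumes, we see that the $G_W$-translates of a member are pairwise equal or disjoint, and form a locally finite family.

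Let $d$ be the distance from a fixed $G_W$-orbit. Each set $\{i\leq d\leq i+1\}\setminus\NN$ is compact modulo $G_W$. So it is covered by the interiors of finitely many orbits of members of $\mathcal{D}$, each of which meets it. Since the diameters are bounded, these orbits together form a locally finite invariant family. Its maximal members $\Omega_k$ are pairwise disjoint, and their interiors cover $W\setminus\NN$.

Close off $\Omega_k$ by applying Lemma \ref{capping} to the canonical neck around its boundary leaf. We get a compact simply connected manifold $Y_k$, on which the stabilizer of $\Omega_k$ acts by isometries. After rescaling, $Y_k$ satisfies the hypotheses of Lemma \ref{round}, with $C'$ independent of $r$. So $Y_k$ is equivariantly a round sphere. The domain $\Omega_k$ is equivariantly the blow-up of $Y_k$ at the tip, and the round leaf $\partial\Omega_k$ is identified linearly with the sphere of rays there.

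Each component of $W\setminus\bigcup_k\mathrm{Int}\,\Omega_k$ is $\hat g$-isometric to $\Sp^{n-1}\times J$, where $J$ is a closed, possibly unbounded, interval. Its stabilizer acts properly and has compact identity component, so it acts on $J$ through a discrete group of isometries. Choose a closed discrete invariant subset of $J$ which contains $\partial J$ and has gaps of length at most $1$, and cut along the corresponding leaves.

Each resulting cylinder has diameter at most $C(n)r$. Its stabilizer acts through $O(n)\times\mathbb{Z}_2$, so it is equivariantly a unit sphere blown up at two antipodal points. All the identifications are isometries of round leaves, hence linear. Thus $W$ is standard, with at most two gluing points on each sphere. \eop

\section{Proof of Theorems \ref{main} and \ref{equiv}}

\noindent{\bf Proof of Theorem \ref{equiv}}.\ \ By Theorem \ref{inj}, $M$ has positive injectivity radius. So Theorem \ref{flow} applies. Choose the parameters as in Lemma \ref{necks} and Proposition \ref{discard}, and use the necks of Lemma \ref{necks}. Hamilton's surgery commutes with $O(n)$, so $G$ acts properly by isometries at all times. We show by backward induction over the surgery times that every time slice is standard.

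Between surgery times the metrics are uniformly bi-Lipschitz, so being standard is unaffected. At a surgery time, let $M^-$ be the manifold before surgery, and let $M'$ be the manifold after surgery, including the discarded components. By the induction hypothesis and Proposition \ref{discard}, $M'$ is standard.

The tips of the surgery caps come in pairs, and the parametrizations of the necks identify the tangent spaces of paired tips linearly. This is a gluing datum on $M'$. There is an equivariant diffeomorphism $M^-\cong(M')^\sharp$ which is the identity outside the surgery necks; compare Lemma 4.1 in \cite{Hu19}.

Write $M'=X^\sharp$, with gluing spheres which avoid the tips. The tips can then be regarded as points of $X$, and we add them to the gluing datum of $X$. This expresses $M^-$ as an equivariant connected sum of the spheres of $X$.

The tips are uniformly separated and $M'$ has bounded curvature. By volume comparison, a set of bounded diameter meets a bounded number of surgery caps. So the number of gluing points on each sphere stays bounded. The pieces have bounded diameter in $M^-$, because a path through a surgery cap can be rerouted along its boundary at bounded cost. Hence $M^-$ is standard.

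It follows that $M$ is standard. The graph of the connected sum is a tree, since $M$ is simply connected.

If $M$ is compact, the tree is finite. We may assume that $G$ acts without inversions, so it fixes a vertex. A unit sphere with one gluing point blows up to a disk with a linear action. So deleting an orbit of terminal vertices, other than the fixed one, does not change the equivariant diffeomorphism type. Repeating this leaves a single sphere. \eop

\noindent{\bf Proof of Theorem \ref{main}}.\ \ Assume (a). By Theorem \ref{inj}, $\OO=M//\Gamma$, where $M$ is a simply connected manifold and $\Gamma$ is a discrete group of isometries. By Theorem \ref{equiv}, $M=X^\sharp$ equivariantly. We may assume that no element of $\Gamma$ exchanges paired points. Then the gluing datum descends to $X//\Gamma$, whose components are the spherical orbifolds $\Sp^n//\Gamma_v$. This proves (b). The pieces form a locally finite family, so the sum is finite when $\OO$ is compact.

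Conversely, assume (b), with $|P_v|\leq N$ for all $v$. We first move the points of $P_v$ a definite distance apart. The group $\Gamma_v$ acts on the linear span of $P_v$ through a group of order at most $N!$. Up to isomorphism, there are finitely many orthogonal representations of such groups in dimension at most $n+1$, and finitely many actions on sets of at most $N$ elements. For each such pair, the equivariant injections of the set into the unit sphere of the representation form a semialgebraic manifold. It has finitely many components, and we fix one configuration in each.

A smooth path of equivariant injections extends to a $\Gamma_v$-equivariant isotopy of $\Sp^n$, by averaging a vector field. So we may assume that distinct points of $P_v$ are at distance at least $3\rho$, for some small $\rho=\rho(n,N)>0$. By polar decomposition, we may also assume that the gluing maps are isometries.

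Now we use the connected sum construction of Micallef-Wang \cite{MW} in rotationally symmetric form. The metric $dt^2+w(t)^2g_{\Sp^{n-1}}$ is PIC if $|w'|<1$ and $ww''<1-w'^2$. Start from $w=\sin t$ at $t=\rho$, and follow the solution of $2ww''=1-w'^2$ inwards. Since $w(1-w'^2)$ is constant, we reach $w'=0$. Continue with $w$ constant, and smooth the two junctions.

Insert this one metric in the $\rho$-ball around every gluing point, and identify the cylindrical ends in pairs. The resulting metric on $\OO$ is complete. It is locally modelled on the unit sphere and on one compact PIC neck, so it satisfies (a). \eop

\noindent{\bf Proof of Corollary \ref{cover}}.\ \ In the preceding proof, $\Gamma$ acts cocompactly on a tree with finite stabilizers. So it is virtually free \cite{Se}. Take a torsion-free, orientation preserving subgroup of finite index. It acts freely on $M$ and on the tree. The quotient of $M$ is an orientable connected sum of spheres along a finite graph, with linear gluing maps. This is $\Sp^n$ or a connected sum of copies of $\Sp^{n-1}\times\Sp^1$. \eop

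\noindent{\bf Proof of Proposition \ref{sharp}}.\ \ The orbifold fundamental group of a connected sum of spherical orbifolds is the fundamental group of a graph of groups with vertex groups $\Gamma_v$. If it is trivial, the sum is a sum of spheres along a tree, and $H_{n-2}=0$. This proves the first assertion.

Consider the metric $g_{\mathbb{H}^2}+w^2g_{\Sp^{n-2}}$, where $w$ is a positive function on $\mathbb{H}^2$. Let $e_1,e_2$ diagonalize $-w^{-1}\nabla^2w$, with eigenvalues $\lambda_1,\lambda_2$. The curvature operator equals $-1$ on $e_1\wedge e_2$, $\lambda_i$ on $e_i\wedge T\Sp^{n-2}$, and $\kappa=(1-|\nabla w|^2)/w^2$ on $\Lambda^2T\Sp^{n-2}$.

Let $\omega$ be a unit bivector spanning an isotropic plane $\Pi$. Put $x=|\omega_{12}|^2$ and $d_i=\frac12-|\iota_{e_i}\omega|^2$. Then $d_i\geq0$, because $e_i$ has projections of equal length on the orthogonal planes $\Pi$ and $\bar\Pi$. The squared norms of the components of $\omega$ in the eigenspaces above are $x$, $\frac12-x-d_i$ and $x+d_1+d_2$. Hence
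\begin{equation*}
\Rm(\omega,\bar\omega)=-\frac{\Delta w}{2w}+(\kappa-1-\lambda_1-\lambda_2)x+\sum_i(\kappa-\lambda_i)d_i.
\end{equation*}
Let $w_0=(\cosh t)^{-1/2}$, where $t$ is the distance from a point of $\mathbb{H}^2$. Then $\Delta w_0\leq-w_0/4$, and $|\nabla w_0|/w_0$ and $|\nabla^2w_0|/w_0$ are bounded. For $w=\epsilon w_0$ or $w=\epsilon(1+w_0)$ with $\epsilon$ small, we get $\Rm(\omega,\bar\omega)\geq-\Delta w/(2w)$. The first choice is complete and uniformly PIC. The second is complete and PIC, with bounded curvature and positive injectivity radius. \eop

\appendix
\section{Appendix: necks and caps}

Let $g_{cyl}$ be the round cylinder metric with scalar curvature $1$. An $\varepsilon$-neck is an open set parametrized by $\Sp^{n-1}/\Gamma\times(-\varepsilon^{-1},\varepsilon^{-1})$, with $\Gamma$ acting freely, on which the rescaled metric is $\varepsilon$-close to $g_{cyl}$ in $C^{[1/\varepsilon]}$. It is centered at the points with $z=0$, where $z$ is the axial coordinate. It is strong if, in the same parametrization, the rescaled flow on the time interval $[-1,0]$ is $\varepsilon$-close to the shrinking cylinder. An $\varepsilon$-cap centered at $x$ is an open set consisting of a compact core, with $x$ in its interior, and an $\varepsilon$-neck attached to the boundary of the core.

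We recall Hamilton's surgery; see \cite{H97}, \cite{B19}, \cite{Hu19}. Fix a rotationally symmetric model metric on $\mathbb{R}^n$ which has the form $e^{-2\varphi(z)}g_{cyl}$ away from the origin, called the tip. Here $\varphi=0$ for $z\leq0$, $\varphi=ce^{-1/z}$ for $0<z\leq1/10$ with $c>0$ small, and the curvature operator is positive for $z>0$ and at the tip. To close off a neck at $z=0$, use $e^{-2\varphi}g$ for $0<z\leq1/20$, and then interpolate to the model with a cutoff function of $z$. A surgery removes the middle of a neck and closes off both sides. These operations commute with isometries acting through $O(n)$.

The next lemma is a variant of a standard property of this construction; compare Propositions 6.17 and 8.2 in \cite{B19}.

\begin{lem}\label{capping}
There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Close off an $\varepsilon_0$-neck of scale $1$. Then the diameter and curvature of the new region are bounded above, and its isotropic curvature is bounded below, by positive constants depending only on $n$. If $\Rm+\eta\II\in C_{\mathrm{PIC2}}$ on the neck for some $\eta\geq0$, then $\Rm+2\eta\II\in C_{\mathrm{PIC2}}$ on the new region.
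\end{lem}

\pf The new metric is $C^2$-close to the model, which is PIC. This gives the first assertion. As $z\to0$ we have $\varphi'=o(\varphi'')$. So in orthonormal frames the new curvature tensor $\Rm'$ satisfies
\begin{equation*}
e^{-2\varphi}\Rm'=(1-\varphi'')\Rm+\varphi''\big(\Rm+dz^2\KN g+o(1)\big).
\end{equation*}
On the cylinder, $\Rm+dz^2\KN g$ has positive curvature operator. Hence there is $z_0(n)>0$ such that, for $0<z\leq z_0$ and small $\varepsilon_0$, the last bracket has positive curvature operator, $0<\varphi''<1$ and $e^{2\varphi}\leq2$. The second assertion follows in this range. For $z\geq z_0$ the new curvature operator is positive if $\varepsilon_0$ is small. \eop

\begin{lem}\label{noquot}
Let $M$ be a complete, simply connected, uniformly PIC manifold of bounded curvature. Then every $\varepsilon_0$-neck in $M$ has $\Gamma=1$.
\end{lem}

\pf The central cross section divides $M$ into two parts $M_1,M_2$. Close off $M_i$ with $D^n//\Gamma$ as in Lemma \ref{capping}. The result is a complete uniformly PIC orbifold of bounded curvature, and its orbifold fundamental group is $\pi_1(M_i)$. By Theorem \ref{inj} it is covered by a manifold, so $\Gamma$ injects into $\pi_1(M_i)$. Hence $\Gamma$ injects into $\pi_1(M_1)*_\Gamma\pi_1(M_2)=\pi_1(M)=1$. \eop

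Finally we recall Hamilton's canonical parametrization (Section C.2 of \cite{H97}; Lemma A.6 and Proposition A.7 of \cite{Hu19}). For small $\varepsilon$, an $\varepsilon$-neck has, away from its ends, a parametrization whose cross sections are spheres of constant mean curvature, called leaves. It is characterized by conditions invariant under isometries and scaling. Where two canonical parametrizations overlap, they differ by an isometry of the cylinder.

As $\varepsilon\to0$, the canonical parametrization approaches the given one in every $C^k$ norm on subnecks of bounded length, up to an isometry of the cylinder. In particular, if $\delta'\ll\delta$, the center of a strong $\delta'$-neck is the center of a strong $\delta$-neck in the canonical parametrization.

Let the components of $M$ be as in Lemma \ref{noquot}, and take $\varepsilon\ll\varepsilon_0$. Let $\NN$ be the union of the leaves which meet the open middle half of some $\varepsilon$-neck. In Section 4, the word leaf refers to these. Each is the central sphere of a canonically parametrized $\varepsilon_0$-neck. The set $\NN$ is open, and the canonical parametrizations define on it a metric $\hat g$ locally isometric to $g_{cyl}$. Both $\NN$ and $\hat g$ are invariant under all isometries of $M$. Since every leaf separates its component, each component of $(\NN,\hat g)$ is the product of a round sphere and an open interval.

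\end{document}
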